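\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\bv}{\mathbf{v}}\newcommand{\bu}{\mathbf{u}}
\newcommand{\bb}{\mathbf{b}}\newcommand{\bw}{\mathbf{w}}
\newcommand{\bn}{\mathbf{n}}\newcommand{\be}{\mathbf{e}}
\newcommand{\bU}{\mathbf{U}}\newcommand{\T}{\mathbf{T}}
\newcommand{\R}{\mathbb{R}}\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}\newcommand{\cX}{\mathcal{X}}
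\newcommand{\cY}{\mathcal{Y}}\newcommand{\vsh}{\mathbf{v}^{\rm sh}}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Two-dimensional compressible Euler equations]{A half-logarithmic
threshold for two-dimensional compressible Euler equations with unbounded vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 76N10, 35R05, 35L60}
\keywords{compressible Euler equations, low regularity solutions, unbounded
vorticity, Strichartz estimate, Fermi acceleration.}

\begin{abstract}
We determine how singular the vorticity may be if the two-dimensional
compressible Euler equations are to have a local solution with
$\nabla\rho,\dv\bv\in L^1_tL^\infty_x$. The threshold is the half-iterate $\fl$
of the logarithm, $\fl\circ\fl=\ln$. Such a solution exists if the acoustic part
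of the data is in $H^s$, $s>\frac{11}{6}$, and the vorticity is distributed no
worse than $\fl(1/|x|)^\kappa$ with $\kappa<1$. The vorticity need not be
differentiable or bounded, and all data in the critical space $H^2$ are allowed.
For every $\kappa>1$ we construct data with no such solution on any time
interval. Their vorticity lies in $L^q$ for every finite $q$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}
This paper concerns the initial value problem
\begin{equation}\label{CE}
\begin{cases}
\partial_t\varrho+\dv(\varrho\bv)=0,\\
\partial_t(\varrho\bv)+\dv(\varrho\bv\otimes\bv)+\nabla p(\varrho)=0,\\
(\varrho,\bv)|_{t=0}=(\varrho_0,\bv_0)
\end{cases}
\end{equation}
for a barotropic fluid in $\R^2$, away from vacuum. The pressure is any smooth
function with $p'>0$. We choose units in which the background density is $1$ and
$p'(1)=1$, and we write $\rho=\ln\varrho$.

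A smooth solution persists as long as
\begin{equation}\label{AL}
\int_0^T\|\nabla\rho,\dv\bv\|_{L^\infty}\,dt<\infty .
\end{equation}
This integral measures the steepening of sound waves, and bounding it is the
central step in the construction of rough solutions. The known bounds require
derivatives of the vorticity, although the vorticity is merely carried by the
flow. We ask what really has to be assumed about it.

\subsection{Background}
The energy method solves \eqref{CE} in $H^s$ for $s>2$ \cite{M}. Without
vorticity, \eqref{CE} is a quasilinear wave equation. After the work of
Bahouri--Chemin \cite{BC}, the exponent for such equations was lowered to
$s>\frac{11}6$ by Tataru \cite{T} and to $s>\frac74$ by Smith--Tataru \cite{ST}.
An--Chen--Yin \cite{ACY} proved ill-posedness of \eqref{CE} in $H^{7/4}$.

Rough rotational flows in three dimensions were constructed by
Disconzi--Luo--Mazzone--Speck \cite{DLMS}, Wang \cite{W} and Andersson--Zhang
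\cite{AZ}. In two dimensions, Zhang \cite{Z1} proved well-posedness for
$(\rho_0,\bv_0)\in H^{\frac74+}$ with specific vorticity $\varpi_0\in H^2$. In
\cite{Z2} the last condition was weakened to $\varpi_0\in H^{3/2}$,
$\nabla\varpi_0\in L^8$, and the sharp regularity of the vorticity was listed as
an open problem. In all these results the vorticity is H\"older continuous.

Far less is needed for incompressible flow. Bounded vorticity gives existence and
uniqueness (Yudovich \cite{Y}), and vorticity in $L^q$, $q>1$, gives existence
(DiPerna--Majda \cite{DM}). Dutrifoy--Hmidi \cite{DH} and Hassainia \cite{H}
obtained rough incompressible flows as low Mach number limits. Their compressible
solutions, however, lie in $H^s$, $s>2$, at each fixed Mach number.

\subsection{Motivation}
The distribution of $\varpi$ with respect to the mass is conserved by
\eqref{CE}. One may therefore hope for a compressible version of the
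DiPerna--Majda theorem, in which regular acoustic data and vorticity in $L^q$
produce a solution satisfying \eqref{AL}. We show that a condition on the
distribution of the vorticity is indeed enough, and that it may allow unbounded
vorticity. We also show that no condition $L^q$, $q<\infty$, is enough, and we
locate the borderline.

\subsection{Statement of the result}
\subsubsection{Some definitions}
\begin{definition}
An \emph{entropy solution} is a weak solution of \eqref{CE} with
$\rho,\bv\in L^\infty([0,T]\times\R^2)$ which satisfies the local energy
inequality with the given initial data. It is \emph{acoustically Lipschitz} if
\eqref{AL} holds.
\end{definition}

\begin{definition}
A \emph{growth function} is a nondecreasing $\Omega:[1,\infty)\to[2,\infty)$ with
$\ln\Omega(N^2)/\ln\Omega(N)\to1$ as $N\to\infty$. Its \emph{index} is
\[
\kappa(\Omega)=\limsup_{N\to\infty}\frac{\ln\Omega(\Omega(N))}{\ln\ln N}.
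\]
The space $Y_\Omega$ is defined by the norm
\[
\|f\|_{Y_\Omega}=\|f\|_{L^2}+\inf\Big\{a>0:\int_{\R^2}(|f|-a\Omega(N))_+\,dx\le
\frac aN\ \text{ for all }N\ge1\Big\}.
\]
\end{definition}
Iterating the condition on $\Omega$ gives, for every fixed $a>0$,
\begin{equation}\label{slow}
\Omega(N^a)=\Omega(N)^{1+o(1)},\qquad \ln\Omega(N)\le(\ln N)^{o(1)}.
\end{equation}
Hence $Y_\Omega\subset L^q$ for $2\le q<\infty$. A typical element of $Y_\Omega$
is $\Omega(1/|x|)$ restricted to the unit disc.

\subsubsection{Statement of results}
\begin{theorem}\label{thm1}
Let $\kappa(\Omega)<1$ and $\frac{11}6<s'<s<2$. For every $M_0>0$ there are
$T_*,M_1>0$ with the following property. If
\begin{equation}\label{data}
\|\rho_0\|_{H^s}+\|\bv_0\|_{L^2}+\|\dv\bv_0\|_{H^{s-1}}
+\|\curl\bv_0\|_{Y_\Omega}\le M_0,
\end{equation}
then \eqref{CE} has a continuous, acoustically Lipschitz solution on $[0,T_*]$
which conserves energy locally. It satisfies

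$\mathrm{(1)}$ the energy estimate
\[
\|\rho\|_{L^\infty_tH^{s'}_x}+\|\bv\|_{L^\infty_tL^2_x}
+\|\dv\bv\|_{L^\infty_tH^{s'-1}_x}+\|\curl\bv\|_{L^\infty_tY_\Omega}\le M_1,
\]

$\mathrm{(2)}$ the Strichartz estimate
$\|\nabla\rho,\dv\bv\|_{L^4_tL^\infty_x}\le M_1$.
\end{theorem}

\begin{theorem}\label{thm2}
Let $\kappa(\Omega)>1$. There are compactly supported $\rho_0,\bv_0$ with
\[
\curl\bv_0\in Y_\Omega,\qquad \rho_0\in W^{2,q},\quad
\bv_0,\ \dv\bv_0\in W^{1,q}\quad\text{for all }q<\infty,
\]
such that \eqref{CE} has no acoustically Lipschitz solution on $[0,T]$ for any
$T>0$. The left side of \eqref{data} can be made arbitrarily small, even with
$s=2$.
\end{theorem}

If $\|f\|_{L^q}\le Cq^a$ for all $q\ge2$, with $a\ge1$, then Chebyshev's
inequality puts $f$ in $Y_\Omega$ with $\Omega=(2+\ln N)^a$, which has index $0$.
This applies to $f\in H^1$ and to $f\in L^2\cap\mathrm{BMO}$. On the other hand,
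$\Omega=\exp\exp\sqrt{\ln\ln N}$ (for large $N$) has index $\infty$. So we obtain
the following.

\begin{corollary}
Every $(\rho_0,\bv_0)\in H^2(\R^2)$ has a local acoustically Lipschitz solution.
The same is false for the class of data with $\rho_0\in H^2$, $\bv_0\in L^2$,
$\dv\bv_0\in H^1$ and $\curl\bv_0\in\bigcap_{q<\infty}L^q$.
\end{corollary}

\begin{remark}
Let $\fl$ be an increasing $C^1$ function near $+\infty$ with $\fl\circ\fl=\ln$;
see \cite{K}. It commutes with $\exp$, and $x-\fl(x)\to\infty$. Hence
$\fl'(e^x)=e^{\fl(x)-x}\fl'(x)$, and $\fl'\to0$. Since
$\ln\ln\fl(N)=\fl(\ln\ln N)$, each power $\fl^\kappa$ is a growth function for
large $N$. By \eqref{slow}, its index is $\kappa$. This gives the formulation in
the abstract.
\end{remark}

\begin{remark}
The case $\kappa(\Omega)=1$ is left open. Theorem \ref{thm1} does not assert
uniqueness, and its acoustic exponent is Tataru's $\frac{11}6$, while
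\cite{Z1,Z2} reach $\frac74$ for much smoother vorticity. Theorem \ref{thm2} says
that \eqref{AL} fails at once for every entropy solution. It does not describe
the singularities.
\end{remark}

\subsection{A sketch of the proof}
A sound ray of frequency $\lambda$ and direction $\bn$ obeys
$\dot\lambda/\lambda\approx-\bn\cdot\nabla\bv\cdot\bn$, and its curvature is
essentially the vorticity \cite[\S68]{LL}. Along a straight ray the right side is
a total derivative. A wave of frequency $\lambda$ sees vorticity of size about
$\Omega(\lambda)$, so its rays are straight below the scale $1/\Omega(\lambda)$.
Only the strain at larger scales can change $\lambda$ by much, and that strain
has size about $\Omega(\Omega(\lambda))$. No derivatives are lost if this rate is
$o(\ln\lambda)$. This is the origin of the index.

For Theorem \ref{thm1}, we first remove the forced, nonpropagating part of the
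acoustic field by a normal form in the sense of Shatah \cite{Sh}. As in
\cite{W,Z1}, we use that the material derivative of the vortical velocity is
better than a general derivative. The main step, Lemma \ref{aver}, shows that the
small-scale strain averages out of the energy identity. We then combine an
estimate with a decreasing regularity exponent, in the manner of \cite{BC0}, with
the Strichartz estimate of \cite{T}.

For Theorem \ref{thm2}, we show that the rate above is attained. On both sides of
a shear layer we place chains of tiny circular vortices, which together form an
exact solution. The chains act as mirrors and send a ray back and forth across
the layer. Every crossing raises its frequency. This is Fermi's mechanism
\cite{F}; for linear waves outside moving obstacles see Popov--Rangelov
\cite{PR}. We follow the ray with a Gaussian beam \cite{R}. The difficulty is
that the strain in the mirrors is much larger than the rate of amplification, so
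the usual energy estimate is useless. We overcome this with a weighted enstrophy
of Arnold's type (cf. \cite{MP,GS}) and a decoupling of sound and vorticity
inside the mirrors.

\subsection{Notations}
We write $\|\cdot\|_q=\|\cdot\|_{L^q(\R^2)}$, $x^\perp=(-x_2,x_1)$ and
$\T=\partial_t+\bv\cdot\nabla$. The symbol $\partial$ denotes the space-time
gradient. For dyadic $\lambda\ge1$, $f_\lambda=P_\lambda f$ is the inhomogeneous
Littlewood--Paley projection, with a real radial symbol, and $\tilde P_\lambda$
is a wider projection with $\tilde P_\lambda P_\lambda=P_\lambda$. By
$\fm_\lambda$ we denote any multiplier $\fm(D/\lambda)$ with a fixed
$\fm\in C_c^\infty(\R^2\setminus0)$. The smooth cutoff $\chi$ equals $1$ on
$[0,\frac12]$ and $0$ on $[1,\infty)$. The relation $X\simeq Y$ means
$X\lesssim Y\lesssim X$, and $a+$ is any number larger than $a$. Symbols
introduced in Section \ref{sec4} are used only there.

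\subsection{Outline of the paper}
Section 2 collects standard tools. Section 3 reduces the theorems to two
propositions on smooth solutions. The first is proved in Section 4, and the
second in Sections 5--7.

\section{Basic estimates and stability}
\subsection{The reduction to a symmetric system}
Let $c=\sqrt{p'(e^\rho)}$, $\sigma=\int_0^\rho c$, $\omega=\curl\bv$ and
$\varpi=\omega/\varrho$. A smooth solution $\bU=(\sigma,\bv)$ satisfies
\begin{equation}\label{sym}
\T\sigma+c\dv\bv=0,\qquad \T\bv+c\nabla\sigma=0,
\end{equation}
and $\T\varpi=0$. We set $L(t)=\|\nabla\sigma\|_\infty+\|\dv\bv\|_\infty$.

\begin{Lemma}[cf. \cite{BKM,Ch}]\label{cont}
Let $\bar\bU$ be a solution which is away from vacuum and bounded with all its
derivatives. If $\bU(0)-\bar\bU(0)\in H^\infty$, the smooth solution $\bU$ can be
continued as long as $\int L\,dt<\infty$.
\end{Lemma}
\begin{proof}
Integration along particle paths bounds $\rho$, $\bv$ and $\omega$. Let
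$X=e+\|\bU-\bar\bU\|_{H^j}$, $j\ge3$. The energy estimate and the logarithmic
Sobolev inequality give
$X'\lesssim(1+\|\nabla\bU\|_\infty)X\lesssim(1+L)X\ln X$.
\end{proof}

\begin{Lemma}[{\cite[Chapter 5]{D}}]\label{ws}
Suppose that an entropy solution and a Lipschitz solution have the same data in
$B(x_0,r)$. Then they agree for $|x-x_0|<r-Ct$, where $C$ depends only on the
$L^\infty$ norms of $(\rho,\bv)$ for the two solutions.
\end{Lemma}

\subsection{Commutator and Strichartz estimates}
\begin{Lemma}[{\cite[Lemmas 2.97 and 2.100]{BCD}}]
For $\frac1q=\frac1{q_1}+\frac1{q_2}$ and $1\le\tau\le2$,
\begin{align}
\|[\fm_\lambda,f]g\|_q&\lesssim\lambda^{-1}\|\nabla f\|_{q_1}\|g\|_{q_2},\label{c1}\\
\|[\fm_\lambda,f]\nabla g\|_2&\lesssim\lambda^{-\tau}\big(\|\nabla f\|_\infty
\|g\|_{B^\tau_{2,\infty}}+\|\nabla g\|_\infty\|f\|_{B^\tau_{2,\infty}}\big).\label{c2}
\end{align}
\end{Lemma}

\begin{Lemma}[{\cite[Theorem 1.1]{T}}]\label{tat}
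Let $g^{\alpha\beta}$ be a Lorentzian metric on $[-1,2]\times\R^2$, bounded with
its inverse, for which the time slices are uniformly spacelike. Suppose
$\|\partial^2g\|_{L^1L^\infty}\le\mu^2$ with $\mu\ge1$. If
$\frac2r+\frac1q=\frac12$, $q<\infty$, and $f$ is supported in this slab and has
spatial frequency $\simeq\lambda$, then
\[
\lambda^{\frac1r+\frac2q}\|f\|_{L^rL^q}\lesssim\mu^{\frac1r}\|\partial f\|_{L^\infty L^2}
+\mu^{\frac1r-1}\|\partial_\alpha(g^{\alpha\beta}\partial_\beta f)\|_{L^1L^2}.
\]
\end{Lemma}

\section{Reduction to the case of smooth initial data}
\begin{proposition}\label{p1}
Under the hypotheses of Theorem \ref{thm1}, assume also that
$\rho_0,\bv_0\in H^\infty$. Then the smooth solution exists on $[0,T_*]$ and
satisfies $\mathrm{(1)}$ and $\mathrm{(2)}$, where $T_*$ and $M_1$ depend only on
$M_0,s,s',\Omega,p$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm1} by Proposition \ref{p1}]
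Mollify $\rho_0$ and $\bv_0$. By convexity, this preserves \eqref{data}. Since
$H^{s'-1}\subset L^{12}$, estimate (1) and the equations bound the resulting
solutions in $W^{1,12}([0,T_*]\times\R^2)$. A subsequence converges locally
uniformly to a solution, which inherits (1) and (2) by weak lower semicontinuity.
The chain rule in $W^{1,12}$ gives the local energy identity.
\end{proof}

Fix a smooth function $\mathcal U$ which equals $0$ on $(-\infty,0]$ and $1$ on
$[1,\infty)$, with $0\le\mathcal U'\le1.01$. Let $\vsh=(M\mathcal U(x_2),0)$.

\begin{proposition}\label{p2}
There is $c_0>0$ with the following property. Let $(M,k)$ run through a sequence
with
\begin{equation}\label{Mk}
M\to0,\qquad k\le M^{-1},\qquad \ln M^{-1}=o(k),
\end{equation}
and let $d=e^{-k}$. Far enough along the sequence there are a time
$T_0\simeq k/M$, a solution $\bar\bU$ as in Lemma \ref{cont}, and smooth data
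$\bU_0=(\sigma_0,\bv_0)$, such that:

$\mathrm{(1)}$ $\bar\bU(0)$ and $\bU_0$ equal $(0,\vsh)$ for $|x|\ge CT_0$. Both
$\bar\bU$ and $\bU_0$ are $o(1)$ in $L^\infty$. Moreover $\dv\bar\bv=0$ and
$|\nabla\bar\sigma|\le d^{1/2}$.

$\mathrm{(2)}$ $\curl(\bv_0-\vsh)$ is bounded by $M^{-5}$ and has support of
measure at most $d^{1/2}$. For each fixed $q<\infty$,
\[
\|\sigma_0\|_{W^{2,q}}+\|\bv_0-\vsh\|_{W^{1,q}}+\|\dv\bv_0\|_{W^{1,q}}=O(d^{1/(2q)}).
\]

$\mathrm{(3)}$ No smooth solution on $[0,T_0]$ with data $\bU_0$ satisfies
$\int_0^{T_0}L\,dt\le c_0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm2} by Proposition \ref{p2}]
\textbf{Step 1. Scaling.} Choose $\epsilon>0$ and a sequence $N\to\infty$ with
$\Omega(\Omega(N))\ge(\ln N)^{1+3\epsilon}$. Set
\[
k=4\ln N,\quad M=\Omega(N)^{-1/10},\quad S=k^{1+\epsilon},\quad r=M/S,\quad
\delta=k^{-\epsilon/2}.
\]
By \eqref{slow}, we have $k=M^{-o(1)}$ and $\ln M^{-1}=k^{o(1)}$, so \eqref{Mk}
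holds. Also $\Omega(M^{-1/2})\ge k^{1+2\epsilon}$ for large $N$. We pass to the
data $\bU_0(x/r)$. The integral $\int L\,dt$ is invariant under this scaling, and
the time in (3) becomes $rT_0\simeq k^{-\epsilon}=o(\delta)$.

\textbf{Step 2. Localization.} Write $\vsh(x/r)=\nabla^\perp\psi$ with
$\psi(0)=0$, and replace this part of the data by
$\nabla^\perp(\chi(|x|/\delta)\psi)$. The data are now supported in
$B(0,\delta)$ and unchanged in $B(0,\delta/2)$. If $|f|\le a$ and $f$ has support
of measure at most $\tau$, then for every $N_0\ge1$
\[
\|f\|_{Y_\Omega}\le a\tau^{1/2}+a/\Omega(N_0)+a\tau N_0.
\]
The vorticity is the sum of three terms, which come from the shear, from the
cutoff and from (2). Up to constants, we may take for $(a,\tau,N_0)$ the triples
\[
(S,\,r,\,M^{-1/2}),\qquad (M/\delta,\,1,\,1),\qquad (M^{-7},\,N^{-2},\,N).
\]
In each case the bound tends to zero. For every $q<\infty$, the Sobolev norms in
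Theorem \ref{thm2} tend to zero as well, since $S^qr\to0$ and $r=d^{o(1)}$.

Pass to a subsequence along which all these norms, and the radii $\delta$, are
summable. Translate the $n$-th datum to a ball $B(x_n,\delta_n)$, where the balls
are disjoint and lie in a bounded set, and add the results. The sum has the
required regularity. Dropping finitely many terms makes it small.

\textbf{Step 3. Using Proposition \ref{p2}.} Suppose these data have an
acoustically Lipschitz solution $\bU$. Let $t_n=r_nT_{0,n}$. Then
$\int_0^{t_n}L\,dt\to0$ for $\bU$. Let $\bU^n$ be the smooth solution with data
$\bU_{0,n}((x-x_n)/r_n)$, without the cutoff. Consider any $t\le t_n$ such that
$\bU^n$ exists on $[0,t]$ and has $\int_0^tL\le c_0$. Then $\bU^n$ is bounded
there uniformly in $n$. By Lemma \ref{ws}, it equals the rescaled $\bar\bU$
outside $B(x_n,Ct_n)$. It equals $\bU$ inside this ball, because
$t_n=o(\delta_n)$. By (1), $\bU^n$ therefore has $\int_0^tL\le c_0/2$ if $n$ is
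large. By continuity and Lemma \ref{cont}, we may take $t=t_n$. This contradicts
(3).
\end{proof}

\section{A bootstrap argument and proof of Proposition \ref{p1}}\label{sec4}
\subsection{The bootstrap assumption}
Let $\bv=\bu+\bb$, where $\dv\bu=0$ and $\bb$ is a gradient. Set
\[
z=\sigma+i|D|^{-1}\dv\bv,\qquad \cP=\T-ic|D|,\qquad
L_1=1+\|\nabla\sigma,\nabla\bb\|_\infty .
\]
Let $\tau(t)=s-\frac12(s-s')t$ and $e_\lambda(t)=\lambda^{-\tau(t)}$. We assume
that on $[0,T]$, $T\le1$,
\begin{equation}\label{boot}
\|\bv\|_2\le B,\qquad \|z_\lambda\|_2\le Be_\lambda\ \text{ for all }\lambda,
\qquad\int_0^TL_1\,dt\le1 .
\end{equation}
Implicit constants in this section may depend on $B$. The frequency $\lambda$ is
large unless stated otherwise.

By \eqref{boot}, $\rho$ is bounded. The integrals
$\int\varrho(|\varpi|-a)_+dx$ are conserved, so $\|\omega\|_{Y_\Omega}\lesssim1$.
Hence $\nabla\bu$ is bounded in $L^q$ for $2\le q<\infty$, and $\sigma,\bv$ are
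bounded in $W^{1,q}$ for $2\le q\le12$. Splitting $\omega$ at height
$C\Omega(\mu^2)$ and using Bernstein's inequality, we get
\begin{equation}\label{umu}
\|\nabla\bu_\mu\|_\infty\lesssim\Omega(\mu^2).
\end{equation}
Put $J=\Omega(\lambda^4)\ln\lambda$, and let $A=A_\lambda$ be the least dyadic
number above $2^{10}J^{1/(2-s)}$. By \eqref{slow}, $A=\lambda^{o(1)}$ and
$A_{\lambda^2}\lesssim A^2$. Also
\begin{equation}\label{uJ}
\|\nabla\bu_\mu\|_\infty\lesssim J(1+\mu/\lambda)^{1/2},\qquad
\|\nabla\bu_{\le\lambda}\|_\infty+\lambda\|\bu_{>\lambda}\|_\infty\lesssim J .
\end{equation}
Consequently
\begin{equation}\label{trans}
\|\bv(\cdot+h)-\bv\|_\infty\lesssim JL_1(|h|+\lambda^{-1}),\qquad
\|[\T,\fm_\lambda]\|_{L^2\to L^2}\lesssim JL_1 .
\end{equation}
The Leray projection $\mathbb P$ annihilates $\T\bv$. Thus
$\T\bu_\mu=[\bv\cdot\nabla,P_\mu\mathbb P]\bv$, and similarly for
$\T\nabla\bu_\mu$. Using \eqref{c1} for the first bound below, and
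$\bv\in C^{5/6}$, $\nabla\bv\in L^{12}$ for the second, we find
\begin{equation}\label{Tu}
\mu\|\T\bu_\mu\|_4+\|\T\nabla\bu_\mu\|_4\lesssim1,\qquad
\|\T\bu_\mu\|_\infty\lesssim\mu^{-2/3}.
\end{equation}
In the same way, \eqref{sym} and \eqref{c1} give
\begin{equation}\label{Tb}
\|\T\nabla\sigma_\mu\|_2+\|\T\nabla\bb_\mu\|_2\lesssim1+\mu^2e_\mu\lesssim\mu^2e_\mu .
\end{equation}
For $\mu=1$ these bounds follow from $\|\partial\bU\|_2\lesssim1$.

\subsection{A normal form}
Since $\sigma=\re z$ and $\bb=-\nabla|D|^{-1}\im z$, the formulas
\[
\cL_\bu z=\bu\cdot\nabla\sigma+i|D|^{-1}\dv(2\bu\cdot\nabla\bb-\bu\dv\bb),\qquad
\cK_\bu=\bu\cdot\nabla P_\lambda-P_\lambda\cL_\bu
\]
define real-linear operators on complex functions. Let
$\Pi=|D|^{-1}\dv(\bu\cdot\nabla\bu)$. The system \eqref{sym} gives
\[
\partial_tz+\bb\cdot\nabla\sigma+c\dv\bb
+i|D|^{-1}\dv(\bb\cdot\nabla\bb+c\nabla\sigma)=-\cL_\bu z-i\Pi .
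\]
Apply $P_\lambda$ and use \eqref{c2} on the left side. This yields
\begin{equation}\label{zeq}
\cP z_\lambda=\cK_\bu z-i\Pi_\lambda+O_{L^2}(L_1e_\lambda).
\end{equation}
The operator $\cK_\bu$ vanishes for constant $\bu$. It is a sum of commutators
$[\fm_\lambda,u^j]$ applied to components of $\nabla\sigma$ and $\nabla\bb$.
Therefore
\begin{equation}\label{K}
\|\cK_{\bu_{\le\nu}}f\|_2\lesssim\|\nabla\bu_{\le\nu}\|_\infty\|\tilde P_\lambda f\|_2,
\qquad \|\cK_\bu f\|_2\lesssim JA\|f\|_2 .
\end{equation}
Here $\nu\le\lambda/64$ in the first bound, and $f$ has frequency
$\lesssim A\lambda$ in the second.

\begin{Lemma}\label{nf}
There are functions $y^\lambda$ of frequency $\simeq\lambda$ such that
\begin{equation}\label{yz}
\|y^\lambda-z_\lambda\|_2\lesssim\lambda^{-2}\ln\lambda,\qquad
\|y^\lambda-z_\lambda\|_\infty\lesssim\lambda^{-3/2}\ln\lambda,
\end{equation}
and, with $\cY=\sum_{\lambda/A<\mu\le A\lambda}y^\mu$,
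\begin{equation}\label{yeq}
\cP y^\lambda=\cK_\bu\cY+O_{L^2}(L_1e_\lambda).
\end{equation}
Moreover
\begin{equation}\label{crude}
\|\cY\|_2\lesssim A^2e_\lambda,\qquad
\|\cP y^\lambda\|_2+\|\cP\cY\|_2\lesssim A^{11}L_1e_\lambda .
\end{equation}
\end{Lemma}
\begin{proof}
By \eqref{uJ},
$\|\cK_\bu z_{>A\lambda}\|_2\lesssim\sum_{\mu>A\lambda}J(\mu/\lambda)^{1/2}e_\mu\lesssim e_\lambda$.
Next let $F=\cK_\bu z_{\le\lambda/A}-i\Pi_\lambda$. We claim that
\begin{equation}\label{F}
\|F\|_2+\|F\|_4\lesssim\lambda^{-1}\ln\lambda,\qquad
\|\T F\|_2\lesssim\lambda L_1e_\lambda .
\end{equation}
The first part of $F$ is a finite sum of terms $\fm_\lambda(\bu_\mu g)$, where
$\mu\simeq\lambda$ and $g$ is a component of $\nabla\sigma_{\le\lambda/A}$ or
$\nabla\bb_{\le\lambda/A}$. Since
$|D|\Pi=\partial_iu^j\partial_ju^i=\partial_i\partial_j(u^iu^j)$, the second part
is a sum of the terms
\[
\lambda^{-1}\fm_\lambda(\nabla\bu_\mu\nabla\bu_{\mu'})\quad(\mu'\le\mu\simeq\lambda),
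\qquad \lambda\,\fm_\lambda(\bu_\mu\bu_{\mu'})\quad(\mu'\simeq\mu\gg\lambda).
\]
H\"older's inequality gives the first bound in \eqref{F}. Now apply $\T$. By
\eqref{trans} and \eqref{Tu}, the terms in which $\T$ falls on $\fm_\lambda$ or
on $\bu$ add up to $O(L_1\lambda^{-1+o(1)})$. This is acceptable because $s<2$.
For the remaining term, \eqref{Tb} gives
\[
\|\bu_\mu\T g\|_2\lesssim J\lambda^{-1}(\lambda/A)^{2-\tau}\le\lambda e_\lambda .
\]
This proves \eqref{F}.

Define $y^\lambda=z_\lambda-i|D|^{-1}\tilde P_\lambda(c^{-1}F)$. Then \eqref{yz}
holds. By \eqref{F}, \eqref{c1} and \eqref{trans},
$\cP(y^\lambda-z_\lambda)=-F+O_{L^2}(L_1e_\lambda)$. Adding \eqref{zeq}, we get
\eqref{yeq} with $\sum z_\mu$ in place of $\cY$. By \eqref{K} and \eqref{yz}, the
replacement costs $\lambda^{-2+o(1)}$. Finally, \eqref{yeq} gives
$\|\cP y^\lambda\|_2\lesssim A^4L_1e_\lambda$. Using this at each frequency $\mu$
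in the sum $\cY$, we obtain \eqref{crude}.
\end{proof}

\subsection{The Strichartz estimate}
\begin{Lemma}\label{str}
We have $\|L_1\|_{L^4(0,T)}\lesssim1$.
\end{Lemma}
\begin{proof}
It suffices to prove, for $y$ of frequency $\simeq\lambda$, that
\begin{equation}\label{56}
\|y\|_{L^4L^\infty}\lesssim\lambda^{\frac56+}\big(\|y\|_{L^\infty L^2}+\|\cP y\|_{L^1L^2}\big).
\end{equation}
Indeed, for $y=y^\lambda$ the bracket is $O(\lambda^{-s'})$ by \eqref{crude}.
Then \eqref{yz} and $s'>\frac{11}6$ show that
$\sum\lambda\|z_\lambda\|_{L^4L^\infty}$ converges.

Normalize the bracket to be $1$. Extend $y$ by zero in time. Extend $(\bv,c-1)$
by reflection, with a cutoff at time scale $T$. For every $2\le q<\infty$,
$\partial(\bv,c)$ is bounded in $L^1L^\infty+L^1L^q$. Convolve $(\bv,c)$ in
space-time with a positive kernel of mass one at scale $\lambda^{-2/3}$, whose
Fourier transform has compact support. The result $(\bv^\flat,c^\flat)$ satisfies
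\[
\lambda^{\frac23}\|(\bv-\bv^\flat,c-c^\flat)\|+\|\partial(\bv^\flat,c^\flat)\|
+\lambda^{-\frac23}\|\partial^2(\bv^\flat,c^\flat)\|\lesssim\lambda^{0+}
\]
in the norm of $L^1L^\infty$. So $\cP^\flat y$ is an $L^2$-valued measure in $t$
of mass $O(\lambda^{\frac13+})$.

Let $Q$ be a smooth cutoff to time frequencies $\lesssim K\lambda$, with $K$ a
large constant. Then $\|[\cP^\flat,Q]y\|_{L^1L^2}\lesssim\lambda^{0+}$. On the
range of $1-Q$, the operator $\partial_t$ dominates the rest of $\cP^\flat$.
Hence $\|(1-Q)y\|_{L^1L^2}\lesssim\lambda^{-\frac23+}$. Interpolation with
$L^\infty L^2$ and Bernstein's inequality give \eqref{56} for $(1-Q)y$.

The function $\cP^\flat Qy$ has space-time frequency $O(\lambda)$. Applying
$\T^\flat+ic^\flat|D|$ to it, we find
$\|\partial_\alpha(g^{\alpha\beta}\partial_\beta Qy)\|_{L^1L^2}\lesssim\lambda^{\frac43+}$,
where $g^{\alpha\beta}$ is the principal part of
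$(\T^\flat)^2-(c^\flat)^2\Delta$. Multiply $Qy$ by a fixed cutoff in time and use
Lemma \ref{tat} with $\mu=\lambda^{\frac13+}$ and $r$ close to $4$. With
Bernstein's inequality, this gives \eqref{56} for $Qy$.
\end{proof}

\subsection{Averaging of the small-scale strain}
\begin{Lemma}\label{aver}
There is an absolute constant $C_1$ such that, for $\bw=\bu_{>\nu}$ and $t\le T$,
\[
\Big|\re\int_0^t\langle\cK_\bw\cY,P_\lambda\cY\rangle\,dt'\Big|
\lesssim A^{C_1}\nu^{-1/2}e_\lambda(t)^2 .
\]
\end{Lemma}
\begin{proof}
The operator $\bw\cdot\nabla$ is skew-adjoint, so we must estimate
$\re\langle P_\lambda^2\cL_\bw\cY,\cY\rangle$. Let $\varphi$ be the symbol of
$P_\lambda^2$. Note that
$\hat\bw(\xi-\xi')\cdot\xi=\hat\bw(\xi-\xi')\cdot\xi'$. Up to a constant, our
expression is the sum of the two forms
\[
\iint i\hat\bw(\xi-\xi')\cdot\xi'\;\varphi(\xi)\,\mathfrak g(\xi,\xi')\,
\hat f(\xi')\hat f(-\xi)\,d\xi\,d\xi' ,
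\]
in which
\[
(f,\mathfrak g)=(\re\cY,\,1)\quad\text{or}\quad
(f,\mathfrak g)=\Big(\im\cY,\ \frac{2\xi\cdot\xi'-|\xi'|^2}{|\xi||\xi'|}\Big).
\]
The substitution $(\xi,\xi')\mapsto(-\xi',-\xi)$ lets us replace
$\varphi(\xi)\mathfrak g(\xi,\xi')$ by
\[
\mathfrak a(\xi,\xi')=\tfrac12\big(\varphi(\xi)\mathfrak g(\xi,\xi')
-\varphi(\xi')\mathfrak g(\xi',\xi)\big).
\]
This symbol vanishes when $|\xi|=|\xi'|$. So for all signs $\iota,\iota'$ the
quotient $\xi'\mathfrak a/(\iota|\xi|+\iota'|\xi'|)$ is smooth. Cut it off to the
region $\lambda/A\lesssim|\xi|,|\xi'|\lesssim A\lambda$. Its derivatives of order
$j$ are then $O(A^{C_j}\lambda^{-j})$. Hence its Fourier transform
$\mathbf k(h,h')$ satisfies
$\iint|\mathbf k|(1+\lambda|h|+\lambda|h'|)\lesssim A^C$.

Express $f$ through $\cY^+=\cY$ and $\cY^-=\bar\cY$. Each form becomes a
superposition, with these weights, of integrals
\[
I=\int w^j\big(\iota\alpha'|D|\alpha+\iota'\alpha|D|\alpha'\big)dx,\qquad
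\alpha=\cY^\iota(\cdot+h),\quad\alpha'=\cY^{\iota'}(\cdot+h').
\]
By \eqref{crude} and \eqref{trans},
$\|(\T-i\iota c|D|)\alpha\|_2\lesssim A^C(1+\lambda|h|)L_1e_\lambda$, and
similarly for $\alpha'$. By \eqref{umu} and \eqref{Tu},
$\|\bw\|_\infty+\|\T\bw\|_\infty\lesssim\nu^{-1/2}$. Therefore
\[
I=-i\int c^{-1}w^j\,\T(\alpha\alpha')\,dx
+O\big(A^C\nu^{-1/2}(1+\lambda|h|+\lambda|h'|)L_1e_\lambda^2\big).
\]
Integrate in time and move $\T$ onto $c^{-1}w^j$. Since $e_\lambda$ increases
with $t$ and $\int L_1\le1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
Take $\nu\simeq A^{2C_1+2}$. Then
$\nu\le\max(\Omega(\lambda),\ln\lambda)^C$. Fix $\kappa'\in(\kappa(\Omega),1)$.
By \eqref{umu}, \eqref{slow} and the definition of the index,
\begin{equation}\label{index}
\|\nabla\bu_{\le\nu}\|_\infty\lesssim\Omega(\nu^2)\ln\nu\lesssim(\ln\lambda)^{\kappa'} .
\end{equation}
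Pair \eqref{yeq} with $y^\lambda$. By \eqref{c1},
$2\re\langle\cP y^\lambda,y^\lambda\rangle=\frac d{dt}\|y^\lambda\|_2^2+O(L_1e_\lambda^2)$.
On the right side we may replace $y^\lambda$ by $P_\lambda\cY$, since they differ
by $\lambda^{-2+o(1)}$ in $L^2$. We use \eqref{K} and \eqref{index} for
$\bu_{\le\nu}$, and Lemma \ref{aver} for $\bu_{>\nu}$. We have
$\int_0^te_\lambda^2\lesssim e_\lambda(t)^2/\ln\lambda$, and
$\int_0^TL_1\lesssim T^{3/4}$ by Lemma \ref{str}. So
\[
\|y^\lambda(t)\|_2^2\le\|y^\lambda(0)\|_2^2
+C(B)\big(T^{3/4}+(\ln\lambda)^{\kappa'-1}+A^{-1}\big)e_\lambda(t)^2 .
\]
Choose $B$ so that the first two bounds of \eqref{boot} hold at $t=0$ with $B/4$.
For $\lambda\ge\lambda_0(B)$ and $T$ small, the last estimate and \eqref{yz} give
$\|z_\lambda\|_2\le\frac B2e_\lambda$. For $\lambda<\lambda_0(B)$, and for
$\|\bv\|_2$, the same improvement follows from $\|\partial_t\bU\|_2\le C(B)$ when
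$T$ is small. Also $\int_0^TL_1\le\frac12$ for small $T$. By continuity and Lemma
\ref{cont}, the solution exists and satisfies \eqref{boot} up to a time
$T_*(B)>0$. This gives (1), and Lemma \ref{str} gives (2).
\end{proof}

\section{A background flow with an accelerated ray}
For the rest of the paper we assume \eqref{Mk} and set
\[
R=M^{-4},\qquad W=M^{-9/2},\qquad m=Wd,\qquad \Lambda=d^{-C_*}.
\]
Note that $M^{-C}=d^{-o(1)}$. Finitely many factors $d^{-C}$ occur below, with
$C$ independent of $C_*$. We fix $C_*$ so large that all of them are at most
$\Lambda^{1/10}$.

\subsection{Vortices and rays}
Define
\[
V(y)=\chi\Big(\frac{|y|}R\Big)\frac{\ln(1+|y|^2)}{2|y|^2}\,y^\perp,\qquad
\omega_R=\curl V .
\]
All derivatives of $V$ are bounded uniformly in $R$. For $|y|\le R/2$ we have
$\omega_R=(1+|y|^2)^{-1}$. Elsewhere $\nabla^j\omega_R=O(R^{-2-j}\ln R)$.

A \emph{vortex} with center $x_j$ is the steady solution with velocity
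$\pm mV((x-x_j)/d)$ and a radial density. With $r=|x-x_j|$, the density is
determined by $c^2\partial_r\rho=|\bv|^2/r$ and by $\rho=0$ for $r\ge Rd$. It
satisfies $\nabla^j\rho=O(m^2d^{-j})$.

We add to the shear flow $(0,\vsh)$ finitely many disjoint vortices. Some rest in
$\{x_2<0\}$, and the others move with velocity $(M,0)$ in $\{x_2>1\}$. The result
is an exact solution $\bar\bU$. With $\bar\T=\partial_t+\bar\bv\cdot\nabla$, it
satisfies
\[
\dv\bar\bv=0,\qquad\bar\T\bar\sigma=0,\qquad|\nabla\bar\bv|\lesssim W,\qquad
|\nabla\bar\sigma|\lesssim mW .
\]

A ray has a position $\gamma(t)$, a frequency $\lambda(t)$ and a direction
$\bn=(\cos\theta,\sin\theta)$. Let $\be=\bn^\perp$ and
$G(t,x)=\bar\bv(t,x)\cdot\bn(t)+\bar c(t,x)$. Let $\partial_n,\partial_e$ be the
derivatives along $\bn(t),\be(t)$. The ray equations and the transverse Jacobi
system are
\begin{gather}
\dot\gamma=\bar\bv+\bar c\,\bn,\qquad\dot\theta=-\partial_eG,\qquad
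\dot\lambda=-\lambda\,\partial_nG,\label{ray}\\
\dot X=\bar cP,\qquad\dot P=-\beta P-(\partial_e^2G)X,\qquad
\beta=\tfrac d{dt}\ln(\lambda^3\bar c^2),\label{jac}
\end{gather}
with all coefficients evaluated at $\gamma(t)$. Since $\dv\bar\bv=0$ and
$\bar\T\bar c=0$, we also have
$\beta=2\be\cdot\partial_e\bar\bv-\partial_nG$. For a complex solution of
\eqref{jac}, the quotient $H=P/X$ satisfies
\begin{equation}\label{ric}
\dot H+\bar cH^2+\beta H+\partial_e^2G=0,\qquad
\lambda^3\bar c^2|X|^2\im H=\text{const}.
\end{equation}

\begin{Lemma}\label{one}
Consider a ray in a uniform region. A vortex of either sign can be placed so that
the ray passes it during the next time interval of length $10Rd$. The ray is
within $d$ of the center at the middle of this interval, and leaves with the same
$\lambda$. Either of the following can be arranged for the transfer matrix
$\mathbf N$ of \eqref{jac}.

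$\mathrm{(1)}$ \emph{(Prism.)} The ray turns by $\pm\alpha$, where
$\alpha\simeq m$ is fixed, and
$\mathbf N=\left(\begin{smallmatrix}1&O(Rd)\\0&1\end{smallmatrix}\right)$.

$\mathrm{(2)}$ \emph{(Lens.)} The ray turns by $O(m)$, and
$\mathbf N=\left(\begin{smallmatrix}1&0\\f&1\end{smallmatrix}\right)+o(1)$ for any
prescribed $|f|\le20$.

During the passage, $\lambda$ changes by a factor $1+o(1)$. The transfer matrix
is the identity up to $o(1)$, except for its lower left entry, which is
$O(M^{-C})$.
\end{Lemma}
\begin{proof}
By Galilean and Euclidean invariance, it is enough to consider a positive vortex
at the origin. Write $x=dy$ and $t=d\tau$. For $|b|\le1$, take the ray with
$y=(0,b)$ and $\theta=0$ at $\tau=0$, and follow it for $|\tau|\le5R$. In these
variables all derivatives of $G$ are $O(m)$, and $\bar c=1+O(m^2)$. So
$\theta=O(mR)$ and $y=(\tau,b)+O(mR^2)$. One more iteration shows that the ray
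turns by $mI(b)+O(m^2R^C)$, where
\[
I(b)=-\int\partial_2V^1(\tau,b)\,d\tau=\int\omega_R(\tau,b)\,d\tau
=\frac{\pi}{\sqrt{1+b^2}}+o(1)\quad\text{in }C^1[-1,1].
\]
The same iteration for $(X,d\cdot P)$ gives the statements about intermediate
times, and
\[
N_{11},N_{22}=1+o(1),\qquad N_{12}=O(Rd),\qquad N_{21}=W(I'(b)+o(1)).
\]
Now $I'(\pm1)=\mp2^{-3/2}\pi+o(1)$. By continuity in $b$, the entry $N_{21}$
takes every value in $[-20,20]$. This gives (2).

The ray is invariant under
$(\tau,y_1,y_2,\theta)\mapsto(-\tau,-y_1,y_2,-\theta)$. So $\lambda$, $\bar c$
and $\partial_e^2G$ are even in $\tau$, while $\beta$ is odd. In particular
$\lambda$ is unchanged and $\det\mathbf N=1$. Moreover $(X,-P)(-\tau)$ solves
\eqref{jac} whenever $(X,P)$ does. Thus $\mathbf N^{-1}$ is obtained from
$\mathbf N$ by changing the signs of the off-diagonal entries, and so
$N_{11}=N_{22}$. If $N_{21}=0$, both diagonal entries are exactly $1$. This gives
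(1).
\end{proof}

\subsection{The construction of the mirrors}
\begin{Lemma}\label{acc}
There are a flow $\bar\bU$ as above and a solution of \eqref{ray}--\eqref{jac} on
$[0,T_0]$, $T_0\simeq k/M$, such that
\begin{gather}
\lambda(0)=\Lambda^2,\qquad\lambda(T_0)\simeq\Lambda^3,\qquad
\im H\simeq1,\qquad|H|\le M^{-C},\notag\\
e^{0.49M(t-t')}\lesssim\lambda(t)/\lambda(t')\lesssim e^{M(t-t')}\qquad(t'\le t).\label{grow}
\end{gather}
There are $O(T_0/m)$ vortices, and they lie in $\{|x|\le CT_0\}$. Their centers
are at least $9Rd$ apart, and at distance at least $M^{1/2}$ from the strip
$\{0\le x_2\le1\}$.
\end{Lemma}
\begin{proof}
\textbf{Step 1. The path.} Let $\bn_0=(-1,1)/\sqrt2$. Start at $(0,-M^{1/4})$
with direction $\bn_0$ and $H=i/3$. We place each vortex where the ray is about
to arrive. One \emph{stage} has three parts. The ray passes a lens. It then runs
freely until $x_2=1+M^{1/4}$. Finally it passes consecutive positive prisms until
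its direction is within $\alpha$ of $-\bn_0$. The next stage runs down to
$x_2=-M^{1/4}$ and uses negative prisms to return to within $\alpha$ of $\bn_0$.
We repeat this, and stop at the end of the first stage with
$\lambda\ge\Lambda^3$.

In the rest frame of its half-plane, each chain of prisms is a regular polygon
along a semicircle, up to an angle $O(M)$. Its radius is
$r_0=(10+o(1))Rd/\alpha\simeq M^{1/2}$. In either rest frame, the coordinate
$x\cdot\bn_0^\perp$ increases by $(2+o(1))r_0$ in every turn. It changes by
$O(M)=o(r_0)$ between turns. Hence the vortices are separated as stated, and the
ray meets each of them only during the passage for which it was placed.

\textbf{Step 2. The frequency.} On a free run, $\bn=\pm\bn_0+O(M)$ and
$\dot\lambda/\lambda=M\mathcal U'(\gamma_2)(\frac12+O(M))$. So a stage takes time
$\sqrt2+o(1)$ and increases $\ln\lambda$ by $(1+o(1))M/\sqrt2$. This proves
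\eqref{grow} and $T_0\simeq k/M$.

\textbf{Step 3. The lenses.} A free run and the following turn together have the
transfer matrix
$\left(\begin{smallmatrix}1&\sqrt2\\0&1\end{smallmatrix}\right)+o(1)$. Suppose
that $|H|\le10$ and $\frac14\le\im H\le\frac12$ at the start of a stage. Since
$2(\im H)^2\le3\im H$, we can choose $|f|\le20$ with
$|1+\sqrt2(H+f)|^2=3\im H$. At the end of the stage, $H$ has become
\[
\frac{H+f}{1+\sqrt2(H+f)}+o(1).
\]
This number has imaginary part $\frac13+o(1)$ and modulus at most $3$, so the
assumption propagates. Within a stage, $|X|$ changes by a bounded factor. The
bounds on $H$ now follow from \eqref{ric} and Lemma \ref{one}.
\end{proof}

\section{An approximate solution}
Let $y_1=\bn\cdot(x-\gamma)$ and $y_2=\be\cdot(x-\gamma)$. Let
$F(\zeta)=\int e^{i\tau\zeta}\chi_0(\tau)\,d\tau$ with
$0\ne\chi_0\in C_c^\infty(1,2)$. This function and its derivatives decay rapidly
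in $\{\im\zeta\ge0\}$. Define
\[
\Phi=\lambda\big(y_1+\tfrac12Hy_2^2\big),\qquad
a(t)=a_*\big(\lambda\bar\varrho(t,\gamma)X\big)^{-1/2},\qquad
\phi=\chi(|y|)\re\big(aF(\Phi)\big).
\]
By \eqref{ric}, we can choose the constant $a_*$ so that
\[
|a|\simeq a_0\lambda^{1/4},\qquad a_0=\epsilon_1M\Lambda^{-27/4}.
\]
The small constant $\epsilon_1\le1$ is fixed at the end, and implicit constants
do not depend on it. Put $\cA=a_0\lambda^{1/2}$ and $\cB=a_0\lambda^{9/4}$. By
\eqref{grow}, $\cB\lesssim\epsilon_1M$ and $\int_0^{T_0}\cB\lesssim\epsilon_1$.
Set
\[
\sigma'=-\bar c^{-1}\bar\T\phi,\qquad
\bv'=\nabla\phi+\bar c^{-1}\bar\omega\,\phi\,\be,\qquad
\varpi'=\bar c^{-1}\phi\,\partial_n\bar\varpi .
\]
Let $\bU'=(\sigma',\bv')$ and $\bU^a=\bar\bU+\bU'$, and let $\varrho^a$ be the
corresponding density. Let $\cR$ be the left side of \eqref{sym} evaluated at
$\bU^a$.

\begin{Lemma}\label{beam}
On $[0,T_0]$ we have
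\begin{gather}
\|\bU'\|_2\lesssim\cA,\qquad\|\nabla^j\bU'\|_\infty\lesssim\lambda^{j-1}\cB\ \ (j\le2),
\qquad\|\nabla\varpi'\|_\infty\le d^{-C}\Lambda^{-2},\label{b1}\\
\|\partial_n\phi\|_2\simeq\cA,\qquad\|\sigma'-\partial_n\phi\|_2=o(\cA),\qquad
\|\phi\|_1\lesssim\cA^2/\cB,\label{b2}\\
\|\cR\|_2\lesssim d^{-C}a_0+\cA\cB,\label{b3}\\
\|\varpi'\|_2+\|\curl\bv^a-\varrho^a\bar\varpi\|_2
+\|\bar\T\varpi'+\bv'\cdot\nabla(\bar\varpi+\varpi')\|_2\le d^{-C}a_0 .\label{b4}
\end{gather}
\end{Lemma}
\begin{proof}
Write $O_j$ for a function bounded by
$d^{-C}|a|\lambda^j(1+\lambda|y_1|+\lambda y_2^2)^{-2}$. Thus
$\|O_{1/2}\|_2\le d^{-C}a_0$. Because $F$ decays rapidly, $y_1$ counts as
$\lambda^{-1}$ and $y_2$ as $\lambda^{-1/2}$, and the cutoff is negligible. In
particular $\phi=O_0$. A derivative $\partial_t$ or $\partial_n$ raises the order
by $1$, and $\partial_e$ raises it by $\frac12$.

Let $\bar\bv_0,G_0$ be the values at $\gamma$. Direct differentiation gives
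\[
\bar\T\Phi+\bar c\lambda=\frac{\dot\lambda}\lambda\Phi+\lambda\Big(\dot\theta y_2+G-G_0
+\tfrac12\dot Hy_2^2+Hy_2\big(\be\cdot(\bar\bv-\bar\bv_0)-\dot\theta y_1\big)\Big).
\]
Expanding in $y$ and using \eqref{ray} and \eqref{ric}, we obtain
\begin{equation}\label{eik}
\bar\T\Phi=-\bar c\lambda\big(1+\tfrac12H^2y_2^2\big)
+O\big(d^{-C}\lambda(|y_1||y|+|y|^3)\big).
\end{equation}
Hence $\bU'=(1,\bn)\,\partial_n\phi+O_{1/2}$, and this relation may be
differentiated in $x$. The bounds \eqref{b1} and \eqref{b2} follow by integrating
first in $y_1$ and using $\im H\simeq1$. For the lower bound in \eqref{b2}, note
that $aF'(\Phi)$ has positive spectrum in $y_1$. Its real part therefore carries
half of its squared $L^2$ norm.

Let $\square=\bar c^{-2}\bar\T^2-\bar\varrho^{-1}\dv(\bar\varrho\nabla\,\cdot)$.
In $\square(aF(\Phi))$, the coefficient of $aF''$ is
$\bar c^{-2}(\bar\T\Phi)^2-\lambda^2(1+H^2y_2^2)$. By \eqref{eik}, this term is
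$O_{1/2}$. At $y=0$, the coefficient of $F'$ equals
\[
-\frac{\lambda a}{\bar c}\Big(2\frac{\dot a}a+\frac{\dot\lambda}\lambda
+\bar c\,\frac{\partial_n\bar\varrho}{\bar\varrho}+\bar cH\Big),
\]
which is zero by the choice of $a$. So $\square\phi=O_{1/2}$. The parts of $\cR$
which are linear in $\bU'$ are
\[
-\bar c\,\square\phi+\bar c\,\bar\varrho^{-1}\partial_e(\bar\varrho\,\bar c^{-1}\bar\omega\phi)
\qquad\text{and}\qquad
\bar\omega\big(\nabla^\perp\phi+\bar c^{-1}\be\,\bar\T\phi\big)+O_0 .
\]
Both are $O_{1/2}$. The remaining terms are $O(\cA\cB)$ in $L^2$ by \eqref{b1}.
This proves \eqref{b3}.

Finally, $\varpi'=O_0$. Both $\curl\bv'$ and
$(\varrho^a-\bar\varrho)\bar\varpi$ equal
$\bar c^{-1}\bar\omega\,\partial_n\phi+O_{1/2}$. Both $-\bar\T\varpi'$ and
$\bv'\cdot\nabla\bar\varpi$ equal
$\partial_n\phi\,\partial_n\bar\varpi+O_{1/2}$. Also
$\bv'\cdot\nabla\varpi'=O_0$, since $|\bU'|\lesssim\lambda^{-1}$. This proves
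\eqref{b4}.
\end{proof}

We take $\bU_0=\bU^a(0)$. By \eqref{b1},
$\|\bU'(0)\|_{C^2}\lesssim a_0\Lambda^{13/2}\le\Lambda^{-1/4}$. The function
$\curl\bv'$ is supported in the support of $\bar\omega$. The vortices cover an
area at most $M^{-C}d$, and $|\nabla\bar\bv|+|\nabla^2\bar\sigma|\lesssim W^2$.
The part of $\curl\bv'(0)$ in the strip can be removed by a harmless change of
the cutoff: from now on we use $\chi(|y|/d)$ in place of $\chi(|y|)$ in $\phi$.
Since $\lambda^{-1/2}\le\Lambda^{-1}$, this does not affect Lemma \ref{beam}, and
$\bU'(0)$ now vanishes in the strip. Parts (1) and (2) of Proposition \ref{p2}
follow.

\section{Stability estimates and proof of Proposition \ref{p2}}
Suppose that $\bU$ is a smooth solution on $[0,T_0]$ with data $\bU_0$ and
$\int_0^{T_0}L\le c_0\le1$. Then $\rho$ is bounded and $|\omega|\lesssim W$.
Write
\[
(\varsigma,\bw)=\bU-\bU^a,\qquad E=\|(\varsigma,\bw)\|_2,\qquad
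\varepsilon(t)=\|\bU-\bar\bU\|_\infty+\Lambda^{-2}.
\]
We work on an initial time interval on which
\begin{equation}\label{boot2}
\|\bU-\bar\bU\|_2\le\Lambda^{-1}.
\end{equation}

Let $\Gamma_\ell(x)=\frac1{2\pi}\chi(|x|/\ell)\ln(|x|/\ell)$. Then
$\Delta\Gamma_\ell=\delta_0-\psi_\ell$, where $\psi_\ell$ is a smooth bump at
scale $\ell$. Every vector field $\mathbf f$ has the local Hodge decomposition
\begin{equation}\label{hodge}
\mathbf f=\psi_\ell*\mathbf f+\nabla\Gamma_\ell*\dv\mathbf f
+\nabla^\perp\Gamma_\ell*\curl\mathbf f .
\end{equation}
Optimizing in $\ell$ gives
$\|\mathbf f\|_\infty^2\lesssim\|\mathbf f\|_2\|\dv\mathbf f,\curl\mathbf f\|_\infty$.
So $\varepsilon^2\lesssim\Lambda^{-1}(L+W)$, and
\begin{equation}\label{eps}
\int\varepsilon\,dt\le\Lambda^{-1/3}.
\end{equation}

From now on $\ell=d^{1/4}$. Let $B_j$ be the disc of radius $2Rd$ around the
center $x_j(t)$ of the $j$-th vortex, and let $\Sigma=\bigcup B_j$. Then
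$|\Sigma|\le M^{-C}d$. By \eqref{eps}, a particle which starts in a vortex, or in
the strip, stays within distance $d$ of it. The integral $\int_{B_j}\omega$ is
therefore conserved, and it is zero. So, in the $\ell$-neighborhood of $\Sigma$,
the function $\curl\bw$ is supported inside the discs $B_j$ and has mean zero on
each of them.

\subsection{The estimate of the vorticity}
Let $K(y)=y^\perp/(2\pi|y|^2)$, $g(y)=(1+|y|^2)^2$ and $\|f\|_g^2=\int g|f|^2$.

\begin{Lemma}\label{arn}
We have $\|\nabla\omega_R\|_g\lesssim\ln R$. If $f$ is real and supported in
$\{|y|\le2R\}$, then $\||y|f\|_1\lesssim(\ln R)^{1/2}\|f\|_g$, and
\[
\Big|\int gf\,(K*f)\cdot\nabla\omega_R\,dy\Big|\lesssim R^{-2}(\ln R)^2\|f\|_g^2 .
\]
\end{Lemma}
\begin{proof}
We have $g\nabla\omega_R=(-2+h)y$, where $h=O(\ln R)$ vanishes for $|y|\le R/2$.
This gives the first bound, and the second is the Cauchy--Schwarz inequality.
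Since $K$ is odd and $y\cdot K(y)=0$, the integral $\int f\,y\cdot(K*f)$ is zero.
As $y\cdot K(y-y')=y'\cdot K(y-y')$, the remaining term is at most
\[
C\ln R\int_{|y|\ge R/2}|f(y)|\int\frac{|y'||f(y')|}{|y-y'|}\,dy'\,dy .
\]
On $\{|y|\ge R/4\}$, the $L^2$ norm of $f$ is $O(R^{-2}\|f\|_g)$. So the region
$|y'|\le R/4$ contributes $O(R^{-2}(\ln R)^{1/2}\|f\|_g^2)$ to the double
integral. By Young's inequality, the rest contributes $O(R^{-2}\|f\|_g^2)$.
\end{proof}

We subtract from the vorticity the effect of the acoustic displacement. Let
$\tilde\varrho=\varrho-\varrho^a$ and $\eta=\nabla\Gamma_\ell*\tilde\varrho$.
Then $\|\eta\|_2\lesssim\ell E$ and $\|\nabla\eta\|_2\lesssim E$. Define
\[
\zeta=\varpi-\bar\varpi-\varpi'-\eta\cdot\nabla\bar\varpi,\qquad
Z^2=d^2\sum_j\int_{B_j}g\Big(\frac{x-x_j}d\Big)\zeta^2\,dx .
\]
On each $B_j$ the function $\zeta$ has compact support. We denote by $\cX$ any
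quantity of the form
\[
M^{-C}\ell\,(E+Z+\|\cR\|_2)+d^{-C}\big(\varepsilon(E+Z)+a_0\big).
\]

\begin{Lemma}\label{vort}
We have $d\,\|\curl\bw-\zeta\|_{L^2(\Sigma)}\le\cX$ and
$\frac d{dt}Z^2\lesssim(M^2+L)Z^2+\cX Z$.
\end{Lemma}
\begin{proof}
The first claim follows from \eqref{b4}, from
$|\varrho-1|\lesssim m+\varepsilon$, and from the identity
\[
\curl\bw=\varrho(\zeta+\eta\cdot\nabla\bar\varpi+\varpi')+\tilde\varrho\,\bar\varpi
+(\varrho^a\bar\varpi-\curl\bv^a).
\]

\textbf{Step 1. The equation for $\zeta$.} We work in the rest frame of either
half-plane. In the $\ell$-neighborhood of $\Sigma$ we then have
$|\bv|+|\varrho^a-1|\lesssim m+\varepsilon$. The continuity equation gives
\[
\dv\bw=-\partial_t\tilde\varrho-\dv\big((\varrho^a-1)\bw+\tilde\varrho\bv\big)+O(|\cR|).
\]
Insert this in \eqref{hodge}. Convolution with $\nabla^2\Gamma_\ell$ is bounded
on $L^2$, and $\|\psi_\ell*\bw\|_\infty\lesssim\ell^{-1}E$. So on $\Sigma$ we
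have $\bw=-\partial_t\eta+\nabla^\perp\Gamma_\ell*\curl\bw+\bw_1$, where
\[
\|\bw_1\|_{L^2(\Sigma)}\lesssim\big(|\Sigma|^{1/2}\ell^{-1}+m+\varepsilon\big)E
+\ell\|\cR\|_2\le\cX .
\]
Using $\T\varpi=\bar\T\bar\varpi=0$, we get
\[
\T\zeta=-(\nabla^\perp\Gamma_\ell*\curl\bw)\cdot\nabla\bar\varpi-\mathcal E,
\]
where
\[
\mathcal E=\bw_1\cdot\nabla\bar\varpi+\bv\cdot\nabla(\eta\cdot\nabla\bar\varpi)
+\bw\cdot\nabla\varpi'+\bar\T\varpi'+\bv'\cdot\nabla(\bar\varpi+\varpi').
\]
Since $|\nabla^j\bar\varpi|\lesssim Wd^{-j}$, the bounds \eqref{b1} and
\eqref{b4} give $d\,\|\mathcal E\|_{L^2(\Sigma)}\le\cX$.

\textbf{Step 2. The weighted estimate.} The weight is radial and at most
$M^{-C}$. So $\bar\T$ annihilates it, and its logarithmic $\T$-derivative is
$O(\varepsilon/d)$. On $|y|\le2R$, let $\zeta_j(y)=\zeta(x_j+dy)$ and
$f_j(y)=\curl\bw(x_j+dy)$. Then $Z^2=d^4\sum\|\zeta_j\|_g^2$. On $B_j$ we have
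$d\,\nabla\bar\varpi=\pm W\nabla\omega_R+O(Wm^2)$. Up to $O(LZ^2+\cX Z)$, the
derivative of $Z^2$ is therefore
\[
2Wd^4\sum_j\mp\int g\,\zeta_j\Big(K*f_j+\sum_{l\ne j}\mathbf h_{jl}\Big)\cdot\nabla\omega_R\,dy ,
\]
where $\mathbf h_{jl}$ is the rescaled field induced by $f_l$.

In the first term we replace $f_j$ by $\zeta_j$, at the cost $\cX Z$, and apply
Lemma \ref{arn}. For the other terms, let $D_{jl}=|x_j-x_l|/d$. The field
$\mathbf h_{jl}$ vanishes if $D_{jl}>2\ell/d$. Since $f_l$ has mean zero and
$|\nabla^2\Gamma_\ell(x)|\lesssim|x|^{-2}$, we have
$|\mathbf h_{jl}|\lesssim D_{jl}^{-2}\||y|f_l\|_1$. The separation of the centers
gives $\sum_lD_{jl}^{-2}\lesssim kR^{-2}$, where the sum is over the relevant
$l$. By Lemma \ref{arn} and Schur's test, the whole expression is
$O(WkR^{-2}(\ln R)^2Z^2+\cX Z)$. Finally $WkR^{-2}(\ln R)^2\lesssim M^2$.
\end{proof}

\subsection{The energy estimate}
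Let $\bv^\sharp=\bar\bv-\vsh=O(m)$ be the velocity of the vortices. Define
\[
\tilde E^2=\int\big(\varsigma^2+|\bw|^2+2c^{-1}\varsigma\,\bv^\sharp\cdot\bw\big)dx
=(1+o(1))E^2 .
\]
\begin{Lemma}\label{en}
We have
\[
\tfrac12\tfrac d{dt}\tilde E^2\le\big(0.505M+C(L+\cB+Wm+W\varepsilon)\big)E^2
+C\big(WZ+\cX+\|\cR\|_2\big)E .
\]
\end{Lemma}
\begin{proof}
Subtracting the equations for $\bU$ and $\bU^a$ gives
\[
\T\varsigma+c\dv\bw=f_0,\qquad\T\bw+c\nabla\varsigma+\bw\cdot\nabla\bar\bv=\mathbf f,
\]
where $\|(f_0,\mathbf f)\|_2\lesssim(\cB+Wm)E+\|\cR\|_2$. We also have
$\T\bv^\sharp=O(W(m+\varepsilon))$. So, up to terms allowed in the statement,
$\frac12\frac d{dt}\tilde E^2$ equals
\[
-\int w^iw^j\partial_i\bar v^j-\int(\dv\bw)\,\bv^\sharp\cdot\bw
-\int\varsigma\,\bv^\sharp\cdot\nabla\varsigma .
\]
The last integral is zero. Integrate the second by parts, and use
$\bw\cdot\nabla\bw=\frac12\nabla|\bw|^2+(\curl\bw)\bw^\perp$. The terms with
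$\nabla\bv^\sharp$ cancel, and what remains is
\[
-M\int\mathcal U'w^1w^2+\int(\curl\bw)\,\bw^\perp\cdot\bv^\sharp .
\]
The first term is at most $0.505ME^2$. By Lemma \ref{vort}, the second is
$O(W(Z+\cX)E)$.
\end{proof}

\subsection{Proof of Proposition \ref{p2}}
Only (3) remains. Let $\cN^2=\tilde E^2+\ell^{-1}Z^2$. Then
$Z\le\ell^{1/2}\cN$, and $M^{-C}\ell^{1/2}=o(M)$. Lemmas \ref{vort} and \ref{en},
together with \eqref{b3}, give
\[
\frac{d\cN}{dt}\le\big(0.51M+C(L+\cB)+d^{-C}\varepsilon\big)\cN+C\cA\cB+d^{-C}a_0 .
\]
At $t=0$ we have $E=0$, and \eqref{b4} gives $\cN(0)\le d^{-C}a_0$. The integrals
of $L$, $\cB$ and $d^{-C}\varepsilon$ are bounded, the last one by \eqref{eps}.
By \eqref{grow}, $e^{0.51M(t-t')}\lesssim(\lambda(t)/\lambda(t'))^{1.1}$, while
$\cA\cB=a_0^2\lambda^{11/4}$. Gronwall's inequality therefore yields
\[
\cN(t)\lesssim d^{-C}a_0\Lambda^{1.1}+M^{-1}\cA(t)\cB(t)
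\lesssim(\epsilon_1+o(1))\,a_0\Lambda^{3/2}.
\]
In particular $\|\bU-\bar\bU\|_2\lesssim a_0\Lambda^{3/2}\le\Lambda^{-5}$. This
improves \eqref{boot2}, so all the estimates hold on $[0,T_0]$.

Let $t\in[T_0-M^{-1},T_0]$. By \eqref{grow}, $\cA\simeq a_0\Lambda^{3/2}$ and
$\cB\simeq\epsilon_1M$. Fix $\epsilon_1$ so small that
$E\le\frac14\|\partial_n\phi\|_2$ on this interval. Then \eqref{b2} gives
\[
\cA^2\lesssim\int(\sigma-\bar\sigma)\,\partial_n\phi\,dx
\le\|\nabla(\sigma-\bar\sigma)\|_\infty\|\phi\|_1
\lesssim\|\nabla(\sigma-\bar\sigma)\|_\infty\,\cA^2/\cB .
\]
Since $\nabla\bar\sigma=o(M)$, we obtain $L\gtrsim\epsilon_1M$ on an interval of
length $M^{-1}$. Thus $\int_0^{T_0}L\,dt\ge c_1$, where $c_1>0$ depends only on
$p$. Taking $c_0<\min(c_1,1)$, we reach a contradiction. This proves Proposition
\ref{p2}, and with it Theorem \ref{thm2}.\qed

\begin{thebibliography}{99}
\bibitem{ACY} X. An, H. Chen, S. Yin, \emph{The Cauchy problems for the 2D
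compressible Euler equations and ideal MHD system are ill-posed in
$H^{7/4}(\R^2)$}, arXiv:2206.14003.
\bibitem{AZ} L. Andersson, H. Zhang, \emph{Well-posedness for rough solutions of
the 3D compressible Euler equations}, arXiv:2208.10132.
\bibitem{BC0} H. Bahouri, J.-Y. Chemin, \emph{\'Equations de transport relatives
\`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides}, Arch.
Rational Mech. Anal. 127 (1994).
\bibitem{BC} H. Bahouri, J.-Y. Chemin, \emph{\'Equations d'ondes
quasilin\'eaires et estimations de Strichartz}, Amer. J. Math. 121 (1999).
\bibitem{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin, \emph{Fourier Analysis and
Nonlinear Partial Differential Equations}, Springer, 2011.
\bibitem{BKM} J. T. Beale, T. Kato, A. Majda, \emph{Remarks on the breakdown of
smooth solutions for the 3-D Euler equations}, Comm. Math. Phys. 94 (1984).
\bibitem{Ch} J.-Y. Chemin, \emph{Dynamique des gaz \`a masse totale finie},
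Asymptotic Anal. 3 (1990).
\bibitem{D} C. Dafermos, \emph{Hyperbolic Conservation Laws in Continuum
Physics}, 4th ed., Springer, 2016.
\bibitem{DM} R. DiPerna, A. Majda, \emph{Concentrations in regularizations for
2-D incompressible flow}, Comm. Pure Appl. Math. 40 (1987).
\bibitem{DLMS} M. Disconzi, C. Luo, G. Mazzone, J. Speck, \emph{Rough sound waves
in 3D compressible Euler flow with vorticity}, arXiv:1909.02550.
\bibitem{DH} A. Dutrifoy, T. Hmidi, \emph{The incompressible limit of solutions
of the two-dimensional compressible Euler system with degenerating initial data},
Comm. Pure Appl. Math. 57 (2004).
\bibitem{F} E. Fermi, \emph{On the origin of the cosmic radiation}, Phys. Rev. 75
(1949).
\bibitem{GS} T. Gallay, V. \v Sver\'ak, \emph{Arnold's variational principle and
its application to the stability of planar vortices}, arXiv:2110.13739.
\bibitem{H} Z. Hassainia, \emph{On the 2D isentropic Euler system with unbounded
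initial vorticity}, arXiv:1310.4710.
\bibitem{K} H. Kneser, \emph{Reelle analytische L\"osungen der Gleichung
$\varphi(\varphi(x))=e^x$ und verwandter Funktionalgleichungen}, J. Reine Angew.
Math. 187 (1950).
\bibitem{LL} L. Landau, E. Lifshitz, \emph{Fluid Mechanics}, 2nd ed., Pergamon,
1987.
\bibitem{M} A. Majda, \emph{Compressible Fluid Flow and Systems of Conservation
Laws in Several Space Variables}, Springer, 1984.
\bibitem{MP} C. Marchioro, M. Pulvirenti, \emph{Some considerations on the
nonlinear stability of stationary planar Euler flows}, Comm. Math. Phys. 100
(1985).
\bibitem{PR} G. Popov, Ts. Rangelov, \emph{Exponential growth of the local energy
for moving obstacles}, Osaka J. Math. 26 (1989).
\bibitem{R} J. Ralston, \emph{Gaussian beams and the propagation of
singularities}, MAA Stud. Math. 23 (1982).
\bibitem{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon
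equations}, Comm. Pure Appl. Math. 38 (1985).
\bibitem{ST} H. Smith, D. Tataru, \emph{Sharp local well-posedness results for
the nonlinear wave equation}, Ann. of Math. 162 (2005).
\bibitem{T} D. Tataru, \emph{Strichartz estimates for second order hyperbolic
operators with nonsmooth coefficients III}, J. Amer. Math. Soc. 15 (2002).
\bibitem{W} Q. Wang, \emph{Rough solutions of the 3-D compressible Euler
equations}, Ann. of Math. 195 (2022).
\bibitem{Y} V. Yudovich, \emph{Non-stationary flows of an ideal incompressible
fluid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).
\bibitem{Z1} H. Zhang, \emph{Low regularity solutions of two-dimensional
compressible Euler equations with dynamic vorticity}, arXiv:2012.01060.
\bibitem{Z2} H. Zhang, \emph{Improved local well-posedness in Sobolev spaces for
two-dimensional compressible Euler equations}, arXiv:2512.08581.
\end{thebibliography}
\end{document}
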